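\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

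\begin{document}

\title{Decay of the black soliton into a solitonic vortex in a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The black soliton of the Gross-Pitaevskii equation is unstable in strips wider than $\sqrt2\pi$, and two solitonic vortices bifurcate from it at this width. We determine the outcome of the instability when the width exceeds the threshold by a small amount, of order $\delta$. A solution which starts near the soliton and moves away from it oscillates, emits sound along the strip, and settles near one of the two solitonic vortices after a time of order $1/\delta$. It then stays there for a time at least $\exp(c/\sqrt\delta)$. No symmetry or spatial localization is imposed on the data, and the relaxation obeys an explicit damping law. The proof compares the work of the sound field on the soliton with the momentum that this field carries away: together they form a perfect square.
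\end{abstract}

\section{Introduction}

We study the long time behaviour of solutions to the Gross-Pitaevskii equation
\begin{equation}
\label{GP}\tag{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0
\end{equation}
on $\Omega=\R\times(0,d)$, with the boundary condition $\partial_y\psi=0$ for $y\in\{0,d\}$. The black soliton
$$
S(x)=\tanh(x/\sqrt2)
$$
is a stationary solution for every width. It is linearly unstable when $d>d_1:=\sqrt2\pi$ \cite{KT,RT}. Aftalion, Gravejat and Sandier \cite{AGS} proved that two stationary solutions with a single vortex, called solitonic vortices, bifurcate from $S$ at $d=d_1$. Such solutions exist for all $d>d_1$ \cite{AN,AS}, and travelling counterparts were constructed in \cite{GrPa} (see also \cite{dLGS}).

These results concern profiles. They do not tell what becomes of a perturbed soliton, a question raised in the introduction of \cite{AGS}. We answer it for widths close to $d_1$: the soliton turns into a solitonic vortex.

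\subsection{Physical motivation}

When a dark soliton is created in an elongated condensate, the long-lived object that is eventually observed is a single vortex \cite{Don,Ku}. Numerical studies connect this vortex with the unstable bending modes of the soliton \cite{BR,KP}. Since \eqref{GP} is Hamiltonian, the conversion requires that the energy gap between the two states be carried away by waves. The formal asymptotics of Pelinovsky, Stepanyants and Kivshar \cite{PSK} predict that, near the instability threshold, the growth of the unstable mode saturates and the soliton oscillates while radiating on both sides.

Rigorous results of this type are available in other settings. For a double well potential, Marzuola and Weinstein \cite{MW} showed that solutions near a symmetry breaking bifurcation shadow a conservative finite dimensional system, and they observed radiation damping numerically. The damping of an internal mode in a small neighbourhood of a stable state is proved for instance in \cite{KMM,SW}. On the line, the black soliton is asymptotically stable \cite{GS}, and the sound emitted by a slowly driven grey soliton is identified in \cite{HM}.

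Here the solution has to be followed from an unstable state to a different one, through a large number of oscillations, in the presence of infinitely many transverse modes. To our knowledge, the nonlinear stage of the transverse instability of a dark soliton had not been described rigorously.

\subsection{Main result}

We set
$$
\delta:=\frac12-\frac{\pi^2}{d^2},\qquad \chi(x):=\sech(x/\sqrt2),\qquad \phi(x,y):=\chi(x)\cos(\pi y/d),
$$
so that $\delta\sim(d-d_1)/d_1$ as $d\searrow d_1$. Integrals over $\Omega$ are taken with respect to $dx\,dy/d$, and $(\cdot,\cdot)$ and $\|\cdot\|$ denote the scalar product and the norm of $L^2(\Omega)$. The energy is
$$
E(\psi):=\int_\Omega\Big(\frac12|\nabla\psi|^2+\frac14(1-|\psi|^2)^2\Big).
$$
By \cite[Theorem 1 and Corollary 1]{AGS}, for small $\delta>0$ there are stationary solutions $\Psi_+$ and $\Psi_-=\overline{\Psi_+}$, each with a single zero, of degree $\mp1$, such that
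\begin{equation}
\label{eq:AGS}
\Psi_\pm=S\pm i\Lambda\sqrt{(d-d_1)/d_1}\;\phi+O(\delta)\quad\text{in }W^{2,\infty}(\Omega),
\end{equation}
where $\Lambda>0$ is a constant whose value we do not use.

We consider initial data $\psi(0)=S+z$, with $z$ in the domain $H^2_N$ of the Neumann Laplacian. The solution is global, with $\psi-S\in C(\R,H^2_N)\cap C^1(\R,L^2)$. This is the argument of Brezis and Gallouet \cite{BG}: conservation of $E$ bounds $\psi-S$ in $H^1$ on bounded time intervals, and their logarithmic inequality then bounds it in $H^2$.

\begin{theorem}
\label{thm:main}
There exist $\delta_0,K>0$ such that the following holds when $0<\delta<\delta_0$ and $\|z\|_{H^1}\le\delta^{3/2}$.

\smallskip\noindent $(i)$ There are real $C^1$ functions $X$, $\gamma$ and $a$ such that, for all $t\in\R$,
$$
\tilde\psi(t,x,y):=e^{-i\gamma(t)}\psi(t,x+X(t),y)=S+ia(t)\phi+h(t),
$$
with $|a|\le K\sqrt\delta$ and $\|\nabla h\|+\|\chi h\|\le K\delta$.

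\smallskip\noindent $(ii)$ The exit time $T_0:=\inf\{t\ge0:|a(t)|=\delta\}$ is finite as soon as $|(\re z,\phi)|>K\sqrt\delta\,\|z\|_{H^1}$.

\smallskip\noindent $(iii)$ For any $\eta>0$, there exist $M_\eta,c_\eta,\delta_\eta>0$ with the following property. If $\delta<\delta_\eta$ and $T_0<\infty$, then $a$ has a constant sign $\pm$ on $[T_0,T_0+e^{c_\eta/\sqrt\delta}]$, and
\begin{equation}
\label{eq:main}
\big\|\chi\big(\tilde\psi(t)-\Psi_\pm\big)\big\|_{H^1}\le\eta\sqrt\delta\qquad\text{for }\quad\frac{M_\eta}{\delta}\le t-T_0\le e^{c_\eta/\sqrt\delta}.
\end{equation}
\end{theorem}

We also describe the transition. Let $L:=-\Delta+2-3\chi^2$, which is invertible on the orthogonal of $S'$, and set
$$
m:=(\phi,L^{-1}\phi),\qquad \nu:=\int_\Omega\phi^4-2\big(S\phi^2,L^{-1}(S\phi^2)\big),\qquad V(a):=-\frac{\delta a^2}{\sqrt2}+\frac{\nu a^4}4.
$$
The numbers $m$ and $\nu$ have positive limits $m_0$ and $\nu_0$ as $\delta\to0$. Let $W_0(A):=-A^2/\sqrt2+\nu_0A^4/4$, whose minimum is $e_*:=-1/(2\nu_0)$. For $e_*<e<0$, let $\cG(e)$ be the time average of $(AA')^2$ along a periodic solution of $m_0A''+W_0'(A)=0$ with energy $m_0A'^2/2+W_0(A)=e$. We define $\fe:[0,\infty)\to(e_*,0]$ by
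\begin{equation}
\label{def:fe}
\int_{\fe(\theta)}^0\frac{de}{\cG(e)}=\frac{\theta}{2\sqrt2}.
\end{equation}
This function decreases from $0$ to $e_*$, which it approaches at the exponential rate $1/(2m_0\nu_0)$.

\begin{theorem}
\label{thm:law}
Fix $M\ge1$. In the setting of Theorem~\ref{thm:main}, assume that $T_0<\infty$, and let $\cE:=\frac m2\dot a^2+V(a)$. For $\delta$ small enough, depending only on $M$, we have
\begin{equation}
\label{eq:law}
\Big|\cE(T_0+t)+\frac1{2\sqrt2}\int_{T_0}^{T_0+t}a^2\dot a^2\Big|\le\delta^{8/3}\big(1+\sqrt\delta\,t\big)\qquad\text{for }0\le t\le M/\delta.
\end{equation}
Moreover, $\delta^{-2}\cE(T_0+\theta/\delta)\to\fe(\theta)$ as $\delta\to0$, uniformly in $\theta\in[0,M]$ and in the initial datum.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item In the norm of \eqref{eq:main}, the distances between $S$, $\Psi_+$ and $\Psi_-$ are of order $\sqrt\delta$. Thus Theorem~\ref{thm:main} is a dichotomy: either $\tilde\psi$ stays within $O(\delta)$ of $S$ for all positive times, or it selects one of the two vortices. The perturbation may be arbitrarily small, and $(ii)$ only leaves out a wedge of aperture $O(\sqrt\delta)$ around a hyperplane.

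\item The solution does contain a vortex when $|a|\gg\delta$. By $(i)$ and Fubini's theorem, we can find a rectangle around $(0,d/2)$ on whose boundary $|h|\le C\delta$ and $|S+ia\phi|\ge c|a|$. The winding number of $\tilde\psi$ along this boundary is that of $\Psi_{\sign a}$.

\item Estimate \eqref{eq:law} is the energy balance of the damped oscillator
$$
m\ddot a+\frac1{2\sqrt2}\,a^2\dot a=\sqrt2\,\delta a-\nu a^3 .
$$
Theorem~\ref{thm:law} shows that the time scale $1/\delta$ in \eqref{eq:main} is sharp. The oscillations take place on the shorter scale $1/\sqrt\delta$.

\item We do not prove convergence as $t\to+\infty$ for a fixed width, and we do not treat widths far from $d_1$. The transverse modes of the strip have arbitrarily small group velocities, and we have no decay estimate for them. They are responsible for the upper limit on $t$ in \eqref{eq:main}.

\item We borrow the weighted norm for the perturbation from \cite{GS}, and the use of a localized momentum from \cite{BGSm,GS,MM}. Time derivatives of small corrections are used to remove oscillating terms, as in normal form arguments and in \cite{KMM}. The main new point is the exact balance in \eqref{eq:square} below, which replaces dispersive estimates.
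\end{enumerate}
\end{remarks}

\section{Sketch of the proofs}
\label{sec:sketch}

This section states the intermediate results and derives the two theorems from them. Throughout, $\delta$ is small, $s:=\|z\|_{H^1}\le\delta^{3/2}$, and the positive constants $c$ and $C$ do not depend on $\delta$, $z$ or $t$. Real and imaginary parts are denoted by the subscripts $1$ and $2$, and $z\cdot z':=\re(z\overline{z'})$. We write $\av f(x)$ for the mean of $f$ with respect to $y$, and $\Omega_\ell:=\Omega\cap\{|x|<\ell\}$.

\subsection{Reduction to an oscillator}

Let $H:=-\Delta-\chi^2$, so that $L=H+2S^2$. We have
$$
HS=0,\qquad H\phi=-\delta\phi,\qquad LS'=0,\qquad S'=\chi^2/\sqrt2,\qquad\|\phi\|^2=\sqrt2 .
$$
We call a function $g$ \emph{odd} if $g(-x,d-y)=-g(x,y)$. The operator $L$ is non-negative, and zero is an isolated simple eigenvalue. Hence $L$ is invertible on odd functions, and we can set
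$$
\phi_*:=L^{-1}\phi,\qquad U:=-L^{-1}(S\phi^2),\qquad Z:=\phi^2+2SU .
$$
The function $\phi_*$ is even in $x$ and proportional to $\cos(\pi y/d)$. The function $U$ is odd in $x$ and only contains the modes $1$ and $\cos(2\pi y/d)$. Both are $O(e^{-|x|/2})$, as are their derivatives. Since $L(x\chi^2)=2\sqrt2S\chi^2$, we have $\av U=-x\chi^2/(4\sqrt2)$, and therefore
\begin{equation}
\label{eq:mu}
\mu:=\int_\Omega Z=\sqrt2+2(U,S)=\frac1{\sqrt2}.
\end{equation}
Note that $m=(\phi,\phi_*)>0$ and $\nu=(Z,\phi^2)=\|Z\|^2+2(HU,U)$. Here $(HU,U)\ge0$, because $U$ vanishes on $\{x=0\}$ and $S$ is a positive solution of $HS=0$ in $\{x>0\}$. Hence $\nu>0$, including for $\delta=0$.

We write $\tilde\psi=S+\eps$, where $X$ and $\gamma$ are chosen so that $(\eps_1,S')=(\eps_2,SS')=0$. We then set
$$
a:=(\eps_2,\phi_*)/m,\qquad b:=-(\eps_1,\phi)/m,\qquad h:=\eps-ia\phi,\qquad r:=h+b\phi_*-a^2U .
$$
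Thus $h_1=\eps_1$, $h_2=r_2$, and
\begin{equation}
\label{eq:orth}
(r_1,S')=(r_1,\phi)=(r_2,SS')=(r_2,\phi_*)=0 .
\end{equation}
The variation of the density is
\begin{equation}
\label{eq:zeta}
\zeta:=|\tilde\psi|^2-S^2=a^2Z-2bS\phi_*+2Sr_1+2a\phi r_2+|h|^2 .
\end{equation}
We use the two quantities
$$
\cN^2:=\|\nabla h\|^2+\|\chi h\|^2+\|\zeta\|^2+a^4,\qquad\|r\|_\loc:=\|e^{-|x|/8}r\|_{H^1}.
$$
By the Cauchy-Schwarz and Poincar\'e-Wirtinger inequalities,
\begin{equation}
\label{eq:growth}
|\av h(x)|\le C(1+|x|)^{1/2}\cN,\qquad\|h-\av h\|_{H^1}\le C\cN .
\end{equation}
In particular $a^2+|b|+\|r\|_\loc\le C\cN$.

\begin{lemma}
\label{lem:sat}
The decomposition above exists for all $t\in\R$, with $C^1$ parameters, and
$$
\cN\le C(\sqrt\delta\,|a|+s),\qquad|a|\le C\sqrt\delta,\qquad\cN\le C\delta,\qquad|(r_2,S')|\le C\delta^{3/2}.
$$
Moreover, $|a(0)|\le Cs$ and $mb(0)=-(z_1,\phi)+O(s^2)$.
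\end{lemma}

\begin{lemma}
\label{lem:mod}
We have $|\dot X|+|\dot\gamma|\le C(\|r\|_\loc+\sqrt\delta\,\cN)$, and
\begin{equation}
\label{eq:ode}
|\dot a-b|+|m\dot b+V'(a)|\le C\big(|a|\,\|r\|_\loc+\delta\cN\big).
\end{equation}
\end{lemma}

The pair $(a,b)$ is therefore close to a conservative oscillator with energy
$$
\cH:=\frac m2b^2+V(a).
$$
This energy is of order $\delta^2$. The damping that we are looking for is of order $\delta^3$ per unit time, far below the errors in \eqref{eq:ode}.

\subsection{Emission of sound}

By \eqref{eq:zeta}, the core carries an extra mass $\mu a^2$. When $a$ varies, this mass has to flow along the strip. Its half rate of change is essentially
$$
\beta:=\mu ab=O(\delta^{3/2}).
$$
We measure the resulting wave at the distance $R:=10^3\log(1/\delta)$ from the core. We say that a term is \emph{negligible} if it is $O(\delta^{10})$. This is the case for the contribution of $\{|x|\ge R/4\}$ to any of our integrals that contains an exponentially localized factor. We write $R^C$ for $CR^C$.

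Let $\omega(x)$ be a multiple of $\sech((|x|-R)/4)$, cut off smoothly at unit scale so that it is supported in $\{R/2\le|x|\le2R\}$, and normalized by $\int_0^\infty\omega=1$. Set $\Phi(x):=\int_0^x\omega$. Then
\begin{equation}
\label{eq:omega}
|\omega'|+|\omega''|\le\tfrac12\omega+\delta^{10},\qquad\omega\le1-|\Phi|+\delta^9,\qquad\int_0^\infty\omega(\ell)\int_{\Omega_\ell}f\,d\ell=\int_\Omega(1-|\Phi|)f .
\end{equation}

We split $\tilde\psi=u+w$, with $u:=\av{\tilde\psi}$. For $|x|\ge R/4$, we write
$$
u=\sign(x)\sqrt{1-q}\,e^{i\varphi},\qquad v:=\partial_x\varphi,\qquad p:=-qv,\qquad p_\perp:=\av{\im(\bar w\,\partial_xw)} .
$$
This lifting is justified by \eqref{eq:modulus} below, which also gives
\begin{equation}
\label{eq:far}
\|q\|_{H^1}+\|v\|_{L^2}+\|w\|_{H^1}\le C(\cN+\delta^{10})\le C\delta\qquad\text{on }\{|x|\ge R/4\}.
\end{equation}
The depression of density and the outward velocity at distance $R$, and the outward momentum, are
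$$
n:=\frac12\int_\R\Big(\omega-\frac12\omega''\Big)q,\qquad k:=\frac12\int_\R\sign(x)\,\omega v,\qquad I:=\int_\R\Phi p .
$$
The part of the remainder which is not escaping sound is measured by
$$
\rho^2:=\delta^3+\int_0^\infty\omega(\ell)\|r\|_\ell^2\,d\ell+\int_{|x|>R/2}|\nabla w|^2,\qquad\|r\|_\ell^2:=\int_{\Omega_\ell}\big(|\nabla r|^2+r_1^2+\chi^2r_2^2\big).
$$
Using \eqref{eq:zeta} to bound $Sr_1$, and \eqref{eq:growth}, we see that
\begin{equation}
\label{eq:rho}
\|r\|_\loc\le C\rho,\qquad\delta^{3/2}\le\rho\le C(\cN+\delta^{3/2})\le C\delta .
\end{equation}
For $R/4\le|x|\le2R$, we also have $|v|+|\partial_xq|\le C|\partial_x\av r|+\delta^{10}$. Hence
\begin{equation}
\label{eq:qr}
q=-2\sign(x)\av{r_1}+O(R\delta^2)\ \text{ there},\qquad\int_{|x|>R/4}(1-|\Phi|)\big(q^2+(\partial_xq)^2+v^2\big)\le C\rho^2 .
\end{equation}

Given two functions of time, we write $f\simeq g$ if $f-g=\dot\cB+\cC$, with
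\begin{equation}
\label{def:simeq}
|\cB|\le R^C\delta^{3/2}\rho,\qquad|\cC|\le C\sqrt R\,\delta\rho^2+R^C\big(\delta^{7/2}+\delta^2|n|\big).
\end{equation}
The next lemma expresses that the work done on the core is a pressure times a mass flux, and that mass is conserved.

\begin{lemma}
\label{lem:work}
We have $\dot\cH\simeq-\beta n$ and $\beta k\simeq-\beta^2/2$.
\end{lemma}

Both quantities $n$ and $k$ make the outward momentum increase, and this momentum costs energy.

\begin{lemma}
\label{lem:virial}
We have $\dot I\ge n^2+2k^2-C\delta\rho^2$.
\end{lemma}

\begin{lemma}
\label{lem:coer}
For $R/4\le\ell\le2R$, we have
\begin{equation}
\label{eq:coer}
E(\psi)-E(S)\ge\cH+c\|r\|_\ell^2+\frac1{\sqrt2}\int_{|x|>\ell}|p|+\frac12\int_{|x|>\ell}|\nabla w|^2-R^C\delta^3,
\end{equation}
and
\begin{equation}
\label{eq:coer-perp}
\frac12\int_{|x|>\ell}|\nabla w|^2\ge\frac1{\sqrt2}\int_{|x|>\ell}|p_\perp|-C\delta^3 .
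\end{equation}
\end{lemma}

We now introduce the energy that is neither in the oscillator nor in outgoing sound,
$$
\cR:=E(\psi)-E(S)-\cH-\frac I{\sqrt2}.
$$
Since $2k^2\ge-2\beta k-\beta^2/2\simeq\beta^2/2$, Lemmas~\ref{lem:work} and~\ref{lem:virial} give
\begin{equation}
\label{eq:square}
\dot\cR\le\beta n-\frac1{\sqrt2}\Big(n^2+\frac{\beta^2}2\Big)+\dot\cB+\cC=-\frac1{\sqrt2}\Big(n-\frac\beta{\sqrt2}\Big)^2+\dot\cB+\cC,
\end{equation}
with $\cB$ and $\cC$ as in \eqref{def:simeq}. The square is the power of the incoming wave. This single inequality keeps the remainder small and forces $n\approx\beta/\sqrt2$, which identifies the damping.

\begin{proposition}
\label{prop:law}
Fix $M\ge1$ and assume that $T_0<\infty$. For $\delta$ small enough depending on $M$, for $T_0\le t\le T_0+M/\delta$ and $\tau:=\sqrt\delta(t-T_0)$, we have $\rho^2\le\delta^{29/10}(1+\tau)$, $\cR\le\delta^{29/10}(1+\tau)$, and
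\begin{equation}
\label{eq:lawb}
\Big|\cH(t)+\frac1{2\sqrt2}\int_{T_0}^ta^2b^2\Big|\le C\delta^{27/10}(1+\tau).
\end{equation}
\end{proposition}

\subsection{Exit, relaxation and confinement}

The next two lemmas follow from the estimates above by arguments on ordinary differential equations. In the second one, the main point is that the solution does not stall near the soliton after its first excursion.

\begin{lemma}
\label{lem:exit}
If $T_0=\infty$, then $|b(0)|\le C\sqrt\delta\,s$.
\end{lemma}

\begin{lemma}
\label{lem:relax}
Fix $M\ge1$ and assume that $T_0<\infty$. For $\delta$ small enough, the function $a$ does not vanish on $[T_0,T_0+M/\delta]$. Moreover, $\delta^{-2}\cH(T_0+\theta/\delta)\to\fe(\theta)$ as $\delta\to0$, uniformly in $\theta\in[0,M]$ and in the initial datum.
\end{lemma}

It remains to prevent the radiated energy from coming back. For this purpose, we use the full momentum $p+p_\perp$ outside a slowly expanding region.

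\begin{lemma}
\label{lem:return}
In the setting of Proposition~\ref{prop:law}, let $T_1:=T_0+M/\delta$. For any $t\ge T_1$,
$$
\cH(t)\le\cH(T_1)+CM\delta^{12/5}+C\delta^2\Big(\frac1R+\sqrt\delta\,\log(R+t-T_1)\Big).
$$
\end{lemma}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Statement $(i)$ is contained in Lemma~\ref{lem:sat}. Statement $(ii)$ follows from Lemma~\ref{lem:exit} and the formula for $b(0)$.

The minima of $V$ are attained at $\pm a_*$, where $a_*^2=\sqrt2\,\delta/\nu$. We first check that
\begin{equation}
\label{eq:Psi}
\Psi_\pm=S\pm ia_*\phi+O(\delta)\quad\text{in }W^{2,\infty}(\Omega).
\end{equation}
By \eqref{eq:AGS}, $\Psi_+=S+i\alpha\phi+f$, with $\alpha$ of order $\sqrt\delta$ and $f=O(\delta)$. The real part of the stationary equation reads $Lf_1+\alpha^2S\phi^2=O(\delta^{3/2})$. Testing it against $U$ gives $(S\phi^2,f_1)=\alpha^2(S\phi^2,U)+O(\delta^{3/2})$. Testing the imaginary part against $\phi$ then gives
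$$
O(\delta^2)=-\sqrt2\,\delta\alpha+\alpha\big(2Sf_1+\alpha^2\phi^2,\phi^2\big)=\nu\alpha(\alpha^2-a_*^2)+O(\delta^2).
$$
Hence $\alpha=a_*+O(\delta)$, which proves \eqref{eq:Psi}.

Let $\eta'>0$ be small, and choose $M\ge1$ such that $\fe(M)\le e_*+\eta'$. By Lemma~\ref{lem:relax}, the sign $\pm$ of $a$ is constant on $[T_0,T_1]$, and $\cH(T_1)\le\min V+2\eta'\delta^2$ for small $\delta$. By Lemma~\ref{lem:return}, if $c_\eta$ is a small enough multiple of $\eta'$ and $\delta$ is small, then
$$
V(a(t))\le\cH(t)\le\min V+3\eta'\delta^2<0\qquad\text{for }T_1\le t\le T_0+e^{c_\eta/\sqrt\delta}.
$$
Thus $a$ keeps its sign on this interval, and $|a\mp a_*|\le C\sqrt{\eta'\delta}$. Together with $(i)$ and \eqref{eq:Psi}, this gives \eqref{eq:main} when $\eta'$ is a small multiple of $\eta^2$. \qed

\subsection{Proof of Theorem~\ref{thm:law}}

By \eqref{eq:ode} and \eqref{eq:rho}, we have $|\dot a^2-b^2|\le C\delta^{3/2}\rho$. In view of the bound on $\rho$ in Proposition~\ref{prop:law}, replacing $b$ by $\dot a$ changes the left-hand side of \eqref{eq:lawb} by at most $CM\delta^{59/20}(1+\tau)$. This gives \eqref{eq:law}, and also $\cE-\cH=o(\delta^2)$. The convergence follows from Lemma~\ref{lem:relax}. \qed

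\subsection{Outline of the paper}

Section~\ref{sec:core} contains the proofs of Lemmas~\ref{lem:sat}, \ref{lem:mod} and~\ref{lem:work}. Section~\ref{sec:far} deals with the radiation, that is with Lemmas~\ref{lem:virial}, \ref{lem:coer} and~\ref{lem:return}, and Proposition~\ref{prop:law}. Lemmas~\ref{lem:exit} and~\ref{lem:relax} are proved in Section~\ref{sec:osc}.

\section{Analysis near the core}
\label{sec:core}

\subsection{A coercivity estimate}

For real $f$, we set $\|f\|_*^2:=\|\nabla f\|^2+\|\chi f\|^2$, and we understand $(Hf,f)$ as $\|\nabla f\|^2-\|\chi f\|^2$.

\begin{lemma}
\label{lem:form}
For any $f$ with $\|f\|_*<\infty$ and any $\alpha\in\R$,
\begin{align*}
(Hf,f)+\tfrac18\|2Sf+\alpha\phi^2\|_{L^2(\Omega_1)}^2+C(f,S')^2&\ge c\big(\|f\|_*^2+\alpha^2\big),\\
(Hf,f)+C\big((f,S')^2+(f,SS')^2+(f,\phi_*)^2\big)&\ge c\|f\|_*^2 .
\end{align*}
For $\ell$ larger than a fixed constant, this remains true when all the integrals are restricted to $\Omega_\ell$.
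\end{lemma}

\begin{proof}
After rescaling $y$, the forms depend continuously on $\delta$, so we may assume that $\delta=0$. In the variable $\xi=S(x)$, the eigenvalue problem $-\Delta f=\lambda\chi^2f$ for the mode $\cos(j\pi y/d)$ is the associated Legendre equation of order $j$. Its eigenvalues are $l(l+1)/2$, with $l\ge j$. Hence $(Hf,f)\ge0$ when $(f,S')=0$, with equality only on the span of $S$ and $\phi$.

For $f$ in this span, $2Sf+\alpha\phi^2$ vanishes on $\Omega_1$ only if $\alpha=0$ (take $x=0$) and $f=0$. Likewise, $(f,SS')=(f,\phi_*)=0$ only if $f=0$. Both forms are thus positive definite on $\{(f,S')=0\}$. They are compact perturbations of $\|f\|_*^2$, so they are coercive on this subspace. Taking $C$ large gives the two inequalities.

Given $f$ on $\Omega_\ell$, extend $\av f$ by constants, and multiply $f-\av f$ by a cut-off function equal to $1$ on $\Omega_{\ell/2}$ and to $0$ outside $\Omega_\ell$. By the Poincar\'e-Wirtinger inequality, the sum $\tilde f$ satisfies $\|\nabla\tilde f\|^2\le(1+C/\ell)\|\nabla f\|^2_{L^2(\Omega_\ell)}$. The other terms are localized, and change by a quantity that is exponentially small in $\ell$ relative to the squared norm of $f$ on $\Omega_\ell$. It suffices to apply the inequalities to $\tilde f$.
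\end{proof}

\subsection{Proof of Lemma~\ref{lem:sat}}

The implicit function theorem provides $C^1$ parameters $X$ and $\gamma$ as long as $\cN$ is less than a fixed small number, since $\|S'\|^2$ and $(S,SS')$ are not zero. At $t=0$, we have $|X|+|\gamma|+|a|+\cN\le Cs$. The formula for $b(0)$ follows, because $\phi$ is orthogonal to the functions of $x$. We now work on an interval on which $\cN$ is small.

We first use the momentum
$$
P:=\lim_{\ell\to\infty}\int_{\Omega_\ell}\im(\bar\psi\,\partial_x\psi)=\int_\Omega\big(\im(\bar z\,\partial_xz)-2S'z_2\big)=O(s),
$$
which is conserved. The function $f:=|u|^2-S^2=\av\zeta-\av{|w|^2}$ satisfies $\|f\|_{L^2}\le C\cN$, since $\|w\|_{H^1}\le C(|a|+\cN)$. Moreover, $f'=2u\cdot\av h'+2S'\av{h_1}$, so that $\|f'\|_{L^2}\le C(1+\|f\|_{L^\infty})\cN$. Therefore
\begin{equation}
\label{eq:modulus}
\big\||u|^2-S^2\big\|_{H^1(\R)}\le C\cN .
\end{equation}
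In particular, we can write $u=\sign(x)|u|e^{i\varphi}$ for $|x|\ge1$, with $\varphi(\pm1)$ small. The limits of $\varphi$ at $\pm\infty$ are both equal to $-\gamma$ modulo $2\pi$. Hence, modulo $2\pi$,
$$
P=\int_{-1}^1\im(\bar uu')-\varphi(1)+\varphi(-1)-\int_{|x|>1}(1-|u|^2)\varphi'+\int_\Omega\im(\bar w\,\partial_xw).
$$
The last integral is $O((|a|+\cN)\cN)$, because $w=ia\phi+h-\av h$ and $\phi$ is real. In the other terms, up to errors $O(\cN^2)$, we can replace $1-|u|^2$ by $1-S^2$, $\varphi$ by $\av{h_2}/S$, and $\im(\bar uu')$ by $S\av{h_2}'-S'\av{h_2}$. Integrating by parts, we obtain
\begin{equation}
\label{eq:P}
P=-2(h_2,S')+O\big((|a|+\cN)\cN\big).
\end{equation}
This is a true equality since both sides are small.

We next use the identity
\begin{equation}
\label{eq:energy}
E(\psi)-E(S)=\int_\Omega\Big(\frac12|\nabla\eps|^2-\frac12\chi^2|\eps|^2+\frac14\zeta^2\Big).
\end{equation}
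Its left-hand side is at most $Cs^2$. On the right-hand side,
\begin{equation}
\label{eq:H2}
(H\eps_2,\eps_2)=-\sqrt2\,\delta a^2-2\delta a(\phi,r_2)+(Hr_2,r_2),
\end{equation}
and, since $\zeta=2Sh_1+a^2\phi^2+2a\phi h_2+|h|^2$,
$$
\tfrac14\|\zeta\|^2\ge\tfrac18\|\zeta\|^2+\tfrac1{16}\|2Sh_1+a^2\phi^2\|^2_{L^2(\Omega_1)}-C(a^2+\cN^2)\cN^2 .
$$
We apply the first inequality of Lemma~\ref{lem:form} to $(h_1,a^2)$ and the second one to $h_2$, using \eqref{eq:orth} and \eqref{eq:P}. This gives
$$
c\cN^2\le C\big(s^2+\delta a^2+(\delta+a^2+\cN^2)\cN^2\big).
$$
Hence $\cN^2\le C(s^2+\delta a^2)$. As $a^2\le\cN$, we obtain $\cN\le C\delta$ and $|a|\le C\sqrt\delta$. By continuity, these bounds hold for all times. The bound on $(r_2,S')$ follows from \eqref{eq:P}. \qed

\subsection{Proof of Lemma~\ref{lem:mod}}

The perturbation solves $\partial_t\eps=-i\big(H\eps+(\zeta+\dot\gamma)(S+\eps)\big)+\dot X(S'+\partial_x\eps)$. Since $L\eps_1=-b\phi-a^2S\phi^2+Lr_1$, this reads
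\begin{align}
\label{eq:E1}
\partial_t\eps_1&=-\delta a\phi+Hr_2+\dot X(S'+\partial_xh_1)+(\zeta+\dot\gamma)(a\phi+r_2),\\
\label{eq:E2}
\partial_t\eps_2&=b\phi-Lr_1-\dot\gamma S-2aS\phi r_2+a\dot X\partial_x\phi+Q,
\end{align}
where $Q:=\dot X\partial_xr_2-S|h|^2-(\zeta+\dot\gamma)h_1$.

We test \eqref{eq:E1} against $S'$ and \eqref{eq:E2} against $SS'$. The left-hand sides vanish, and we obtain
$$
|\dot X|+|\dot\gamma|\le C\big(\|r\|_\loc+(|a|+\cN+|\dot X|+|\dot\gamma|)\cN\big).
$$
This proves the first estimate. In particular, $|\dot X|+|\dot\gamma|\le C\cN$.

We next test \eqref{eq:E2} against $\phi_*$. Since $(Lr_1,\phi_*)=(S,\phi_*)=(\partial_x\phi,\phi_*)=0$, we get
\begin{equation}
\label{eq:adot}
m(\dot a-b)=-2a(S\phi\phi_*,r_2)+O(\cN^2).
\end{equation}
Finally we test \eqref{eq:E1} against $\phi$ and insert \eqref{eq:zeta}. We use $(Z,\phi^2)=\nu$, and the relations $(S\phi_*,\phi^2)=(\partial_x\phi_*,\phi)=(\partial_xU,\phi)=0$, which hold by symmetry. This gives
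\begin{equation}
\label{eq:bdot}
\begin{split}
m\dot b+V'(a)={}&-a\big(2(S\phi^2,r_1)+\sqrt2\,\dot\gamma\big)+\big(\delta\phi-a^2(2\phi^3+Z\phi)+2bS\phi\phi_*,\,r_2\big)\\
&+O\big(\|r\|_\loc^2+\sqrt\delta\,\cN^2\big).
\end{split}
\end{equation}
Estimate \eqref{eq:ode} follows from \eqref{eq:adot}, \eqref{eq:bdot} and Lemma~\ref{lem:sat}. \qed

\subsection{Proof of Lemma~\ref{lem:work}}

By Lemmas~\ref{lem:sat} and~\ref{lem:mod}, the quantities $b$, $\dot a$, $\dot X$ and $\dot\gamma$ are $O(\delta)$, while $\dot b$ and $\dot a-b$ are $O(\delta^{3/2})$. We call a \emph{slow coefficient} a function $\sigma(t)$ with $\sigma=O(\delta^2)$ and $\dot\sigma=O(\delta^{5/2})$. Examples are $\delta b$, $a^2b$, $b^2$ and $aV'(a)$. By \eqref{eq:ode} and \eqref{eq:rho},
$$
\dot\beta=\sigma_0+O(\delta\rho),\qquad\text{where }\sigma_0:=\mu\big(b^2-aV'(a)/m\big)\text{ is a slow coefficient}.
$$
The Leibniz rule then gives
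\begin{equation}
\label{eq:ipp}
\sigma\dot f\simeq0\ \text{ if }|f|\le R^C\delta,\qquad\qquad\beta\dot f\simeq-\sigma_0f\ \text{ if }|f|\le C\sqrt R\,\rho .
\end{equation}

We call a \emph{test function} a smooth odd function $g$, which is a combination of the modes $\cos(j\pi y/d)$ for $0\le j\le3$, and which satisfies $|g|\le R^Ce^{-(|x|-2R)_+/4}$. By \eqref{eq:growth}, we have $|(g,h)|+|(g,r)|\le R^C\delta$ and $|(g,Q)|\le R^C\delta^2$ for such functions.

\setcounter{step}{0}
\begin{step}
Let $g_R:=\frac12\sign(x)\omega$ and $\vartheta:=(g_R,r_2)$. Then $|\vartheta|\le C\sqrt R\,\rho$ and
\begin{equation}
\label{eq:gamma}
\dot\gamma=n-\dot\vartheta+O(R^C\delta^2).
\end{equation}
\end{step}

The bound on $\vartheta$ follows from $|\av{r_2}(\ell)-\av{r_2}(-\ell)|\le\sqrt{2\ell}\,\|r\|_\ell$. Up to negligible terms, $(g_R,S)=1$ and $Lg_R=2g_R-g_R''$. Hence $(g_R,Lr_1)=-n+O(R\delta^2)$ by \eqref{eq:qr}. It remains to test \eqref{eq:E2} against $g_R$.

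\begin{step}
For any slow coefficient $\sigma$ and any test function $g$, we have $\sigma(g,r_2)\simeq0$ and $\sigma(g,r_1)\simeq0$.
\end{step}

By \eqref{eq:orth}, subtracting multiples of $SS'$ and $\phi_*$ from $g$ does not change $(g,r_2)$. We may therefore assume that $(g,S)=(g,\phi)=0$. We claim that $g=HG$ for a test function $G$.

The mean $\av g$ is odd in $x$, and $\int_0^\infty S\av g=0$. We can thus take
$$
\av G(x):=S(x)\int_{|x|}^\infty\frac1{S(x')^2}\int_0^{x'}S\av g\;dx',
$$
which has the required decay. On the modes $j\ge1$, the essential spectrum of $H$ lies above $1/4$, and the only eigenvalue below $1/4$ is the one of $\phi$. Hence $H$ is uniformly invertible on the orthogonal of $\phi$ in these modes. Its inverse preserves oddness and the decay rate $1/4$. This proves the claim.

We test \eqref{eq:E1} against $G$. As $G$ is odd, $(G,S')=0$, and we obtain
$$
(g,r_2)=(G,Hr_2)=\frac d{dt}(G,h_1)+O(R^C\delta^{3/2}).
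$$
The first assertion follows from \eqref{eq:ipp}.

For the second one, we test \eqref{eq:E2} against the test function $G:=L^{-1}g$. Since $\partial_t\eps_2=\dot a\phi+\partial_tr_2$, this gives
$$
(g,r_1)=-\frac d{dt}(G,r_2)-\dot\gamma(G,S)+O(R^C\delta^{3/2}).
$$
We conclude with \eqref{eq:gamma} and \eqref{eq:ipp}, since $R^C\sigma n$ is an admissible error in \eqref{def:simeq}.

\begin{step}
We have $\dot\cH\simeq-\beta n$.
\end{step}

We write $\dot\cH=b(m\dot b+V'(a))+V'(a)(\dot a-b)$, and insert \eqref{eq:adot} and \eqref{eq:bdot}. The functions $\phi$, $\phi^3$, $Z\phi$ and $S\phi\phi_*$ are test functions, and they come with slow coefficients. The remainders are $O(\delta\rho^2+\delta^{7/2})$. By Step~2,
$$
\dot\cH\simeq-ab\big(2(S\phi^2,r_1)+\sqrt2\,\dot\gamma\big).
$$
Testing \eqref{eq:E2} against $U$ and using \eqref{eq:mu}, we find
$$
2(S\phi^2,r_1)+\sqrt2\,\dot\gamma=\mu\dot\gamma+2\frac d{dt}(U,r_2)+4a(S\phi U,r_2)+O(\delta^2).
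$$
The functions $U$ and $S\phi U$ are test functions. Hence $\dot\cH\simeq-\beta\dot\gamma$ by \eqref{eq:ipp} and Step~2. Finally, Step~1, \eqref{eq:ipp} and Step~2 give
$$
\beta\dot\gamma\simeq\beta n+\sigma_0(g_R,r_2)\simeq\beta n .
$$

\begin{step}
We have $\beta k\simeq-\beta^2/2$.
\end{step}

Let $\cM:=\int_\Omega(1-|\Phi|)\zeta-\mu a^2$. By \eqref{eq:zeta},
$$
\cM=2\big((1-|\Phi|)S,r_1\big)+O(\delta^{3/2})=O(\sqrt R\,\rho).
$$
The continuity equation reads
$$
\partial_t\zeta=-2\operatorname{div}\im\big(\overline{\tilde\psi}\,\nabla\tilde\psi\big)+\dot X\partial_x(S^2+\zeta).
$$
On the support of $\omega$, the mean longitudinal current is $v+p+p_\perp$. Multiplying by $1-|\Phi|$ and using \eqref{eq:far}, we obtain $2\mu a\dot a+\dot\cM=-4k+O(\delta^2)$. Since $a(\dot a-b)=O(\delta^2)$, it follows from \eqref{eq:ipp} and Step~2 that
$$
4\beta k\simeq-2\beta^2-\beta\dot\cM\simeq-2\beta^2+\sigma_0\cM\simeq-2\beta^2 .
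$$
This completes the proof of Lemma~\ref{lem:work}. \qed

\section{Analysis away from the core}
\label{sec:far}

\subsection{Proof of Lemma~\ref{lem:virial}}

We first derive local laws for $p$ and $p_\perp$ in $\{|x|\ge R/4\}$. These densities are invariant under phase shifts, so we compute in the original frame and restore the term in $\dot X$ at the end.

The mean solves $i\partial_tu+\partial_x^2u+qu=F$, where
$$
F:=\av{|\psi|^2\psi}-|u|^2u,\qquad|F|\le C\av{|w|^2+|w|^3}.
$$
In terms of $q$ and $\varphi$, this equation becomes
$$
\partial_tq=2\partial_x\big((1-q)v\big)-2(iu)\cdot F,\qquad\partial_t\varphi=\frac{\partial_x^2|u|}{|u|}-v^2+q-\frac{u\cdot F}{|u|^2}.
$$
Differentiating $p=-qv$, we obtain
\begin{equation}
\label{eq:p}
\partial_tp-\dot X\partial_xp+\partial_x\Pi=2\,\partial_xu\cdot F,
\end{equation}
with
$$
\Pi:=(\partial_x|u|)^2+(1-2q)v^2+\frac{q^2}2+q\frac{\partial_x^2|u|}{|u|}-q\frac{u\cdot F}{|u|^2}.
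$$

Let $\mathcal W(\psi):=(1-|\psi|^2)^2/4$. The transverse part solves $i\partial_tw+\Delta w=\nabla\mathcal W(\psi)-\av{\nabla\mathcal W(\psi)}$, so that
$$
\partial_tp_\perp=-\partial_x\av{2|\partial_xw|^2-\tfrac12\partial_x^2|w|^2+w\cdot\nabla\mathcal W(\psi)}+2\av{\partial_xw\cdot\nabla\mathcal W(\psi)}.
$$
The last term equals $2\partial_x\av{\mathcal W(\psi)-\mathcal W(u)}-2\,\partial_xu\cdot F$. In the expansion of
$$
\av{w\cdot\nabla\mathcal W(u+w)-2\mathcal W(u+w)+2\mathcal W(u)},
$$
the linear terms have mean zero and the quadratic terms cancel. Hence
\begin{equation}
\label{eq:pperp}
\partial_tp_\perp-\dot X\partial_xp_\perp+\partial_x\Pi_\perp=-2\,\partial_xu\cdot F,
\end{equation}
with
$$
\Pi_\perp:=\av{2|\partial_xw|^2-\tfrac12\partial_x^2|w|^2+(u\cdot w)|w|^2+\tfrac12|w|^4}.
$$
These identities hold in the sense of distributions for our $H^2$ solutions.

Let $g\ge0$ be smooth and compactly supported in $\{|x|\ge R/4\}$. We integrate by parts the term containing $\partial_x^2|u|$, using $\partial_x|u|=-\partial_xq/(2|u|)$ and $\|q\|_{L^\infty}\le C\delta$. This gives
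\begin{equation}
\label{eq:Pi}
\int_\R g\Pi=\int_\R gv^2+\mathcal V_g(q)+O\Big(\delta\int_\R(g+|g'|)\big(q^2+(\partial_xq)^2+v^2\big)+\int_\R g|q||F|\Big),
\end{equation}
where
$$
\mathcal V_g(f):=\int_\R\Big(\frac g2f^2+\frac{3g}4f'^2-\frac{g''}4f^2\Big).
$$

We now multiply \eqref{eq:p} by $\Phi$:
$$
\dot I=\int_\R\omega\Pi-\dot X\int_\R\omega p+2\int_\R\Phi\,\partial_xu\cdot F .
$$
By the Poincar\'e-Wirtinger and Sobolev inequalities, $\|F\|_{L^2(|x|>R/2)}\le C\rho^2$. Combining this with \eqref{eq:omega}, \eqref{eq:far}, \eqref{eq:qr} and \eqref{eq:Pi}, we obtain
$$
\dot I\ge\int_\R\omega v^2+\mathcal V_\omega(q)-C\delta\rho^2 .
$$
Since $\int_\R\omega=2$, the first term is at least $2k^2$. By the definition of $n$, we have $\mathcal V_\omega(q)=n^2+\mathcal V_\omega(q-n)$, and $\mathcal V_\omega(q-n)\ge-\delta^{10}$ by \eqref{eq:omega}. \qed

\subsection{Proof of Lemma~\ref{lem:coer}}

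We split the integral in \eqref{eq:energy} at $|x|=\ell$.

In $\Omega_\ell$, we deduce from \eqref{eq:growth} that
$$
\int_{\Omega_\ell}\zeta^2=\int_{\Omega_\ell}(2Sh_1+a^2\phi^2)^2+O\big(\delta^{3/2}\|r\|_\loc+R^C\delta^3\big).
$$
We insert $h_1=a^2U-b\phi_*+r_1$, and use $LU=-S\phi^2$, $L\phi_*=\phi$, $(r_1,\phi)=0$ and \eqref{eq:H2}. The terms containing $\phi$, $\phi_*$ or $U$ can be integrated over $\Omega$ at a negligible cost. We find that the contribution of $\Omega_\ell$ is
$$
\cH+\frac12\int_{\Omega_\ell}\big(|\nabla r|^2-\chi^2|r|^2+2S^2r_1^2\big)+O\big(\delta^{3/2}\|r\|_\loc+R^C\delta^3\big).
$$
We apply Lemma~\ref{lem:form} on $\Omega_\ell$, to $(r_1,0)$ and to $r_2$. By \eqref{eq:orth} and the bound $|(r_2,S')|\le C\delta^{3/2}$, the integral is at least $c\|r\|_\ell^2-C\delta^3$. Since $\|r\|_\loc\le C\|r\|_\ell+\delta^{10}$, Young's inequality shows that the contribution of $\Omega_\ell$ is at least $\cH+c\|r\|_\ell^2-R^C\delta^3$.

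Up to a negligible term, the contribution of $\{|x|>\ell\}$ is the energy of $\tilde\psi$ in this region. By Jensen's inequality, the mean of its density is at least
$$
\frac{1-q}2v^2+\frac14\big(q-\av{|w|^2}\big)^2+\frac12\av{|\nabla w|^2}\ge\frac{|p|}{\sqrt2}+\frac12\av{|\nabla w|^2}-\frac{|q|}2\big(v^2+\av{|w|^2}\big).
$$
The integral of the last term is $O(\delta^3)$ by \eqref{eq:far}. This proves \eqref{eq:coer}.

Finally, the Poincar\'e-Wirtinger inequality gives $|p_\perp|\le\frac d{2\pi}\av{|\nabla w|^2}$. Since $d/\pi=\sqrt2+O(\delta)$, estimate \eqref{eq:coer-perp} follows from \eqref{eq:far}. \qed

\subsection{Proof of Proposition~\ref{prop:law}}

We multiply \eqref{eq:coer} by $\omega(\ell)$ and integrate in $\ell$. The term containing $p$ becomes $\int|\Phi||p|/\sqrt2\ge I/\sqrt2$. Moreover, $w$ and $r-\av r$ differ by a negligible function on $\{|x|>R/2\}$. Hence
\begin{equation}
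\label{eq:Rlow}
\cR\ge c\rho^2-R^C\delta^3 .
\end{equation}

At time $T_0$, we have $|a|=\delta$, so that $\cN\le C\delta^{3/2}$ by Lemma~\ref{lem:sat}. By \eqref{eq:far} and \eqref{eq:rho}, it follows that $\rho^2+|\cH|+|I|\le C\delta^3$ and $\cR\le C\delta^3$ at this time.

Set $\tilde n:=n-\beta/\sqrt2$. Then $R^C\delta^2|n|\le\tilde n^2/10+R^C\delta^{7/2}$. Integrating \eqref{eq:square} therefore gives
$$
\cR(t)+\frac12\int_{T_0}^t\tilde n^2\le R^C\delta^{3/2}\rho(t)+R^C\delta^3(1+\tau)+C\sqrt R\,\delta\int_{T_0}^t\rho^2 .
$$
We combine this with \eqref{eq:Rlow}, Young's inequality and Gronwall's lemma. For $t-T_0\le M/\delta$, the three quantities $\rho^2$, $\cR$ and $\int_{T_0}^t\tilde n^2$ are at most
$$
R^Ce^{CM\sqrt R}\,\delta^3(1+\tau).
$$
Since $R$ is a multiple of $\log(1/\delta)$, this is less than $\delta^{29/10}(1+\tau)$ for small $\delta$.

We finally integrate the relation $\dot\cH\simeq-\beta^2/\sqrt2-\beta\tilde n$. Note that $\beta^2/\sqrt2=a^2b^2/(2\sqrt2)$. By the Cauchy-Schwarz inequality,
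$$
\int_{T_0}^t\big(|\beta|+R^C\delta^2\big)|\tilde n|\le C\delta^{3/2}\Big(\frac\tau{\sqrt\delta}\Big)^{1/2}\delta^{29/20}(1+\tau)^{1/2}\le C\delta^{27/10}(1+\tau).
$$
The other terms in \eqref{def:simeq}, and $\cH(T_0)$, contribute at most $MR^C\delta^{29/10}(1+\tau)$. This proves \eqref{eq:lawb}. \qed

\subsection{Proof of Lemma~\ref{lem:return}}

Let $\Theta_0$ be smooth, odd and non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $t\ge T_1$, we set
$$
\ell(T_1):=\frac R4,\qquad\dot\ell:=\frac1\ell+\sqrt\delta,\qquad\Theta(t,x):=\Theta_0\Big(\frac x{\ell(t)}\Big),\qquad J:=\int_\R\Theta\,(p+p_\perp).
$$
Lemma~\ref{lem:coer}, applied on the slab $\Omega_{R/4}$, gives
$$
\cH(t)\le E(\psi)-E(S)-\frac{J(t)}{\sqrt2}+R^C\delta^3 .
$$
At time $T_1$, we have $|\Theta-\Phi|\le1-|\Phi|$. Hence $|J-I|\le C\rho^2$ by \eqref{eq:qr} and the definition of $\rho$. By Proposition~\ref{prop:law}, $\rho^2$ and $\cR$ are at most $2M\delta^{12/5}$ at this time. Therefore
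\begin{equation}
\label{eq:HJ}
\cH(t)\le\cH(T_1)+CM\delta^{12/5}-\frac{J(t)-J(T_1)}{\sqrt2}.
\end{equation}

The source terms cancel when we add \eqref{eq:p} and \eqref{eq:pperp}, so that
$$
\dot J=\int_\R\partial_x\Theta\,(\Pi+\Pi_\perp)+\int_\R\big(\partial_t\Theta-\dot X\partial_x\Theta\big)(p+p_\perp).
$$
We have $|\partial_x^j\Theta|\le C\ell^{-j}$. By \eqref{eq:far}, \eqref{eq:Pi} and the Sobolev embedding theorem, the first integral is at least
$$
\int_\R\partial_x\Theta\,\big(v^2+2\av{|\partial_xw|^2}\big)-C\Big(\frac{\delta^2}{\ell^3}+\frac{\delta^3}\ell\Big).
$$
In the second one, $|\partial_t\Theta-\dot X\partial_x\Theta|\le3\dot\ell\,\partial_x\Theta$, and
$$
3\dot\ell\,(|p|+|p_\perp|)\le v^2+2\av{|\partial_xw|^2}+C\dot\ell^2\big(q^2+\av{|w|^2}\big).
$$
Since $\dot\ell^2\ge\ell^{-2}+\delta$, we conclude that
$$
\dot J\ge-C\delta^2\frac{\dot\ell^2}\ell=-C\delta^2\Big(\frac1{\ell^2}+\frac{\sqrt\delta}\ell\Big)\dot\ell .
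$$
We integrate this inequality, use $\ell(t)\le R+t-T_1$, and insert the result into \eqref{eq:HJ}. \qed

\section{Analysis of the oscillator}
\label{sec:osc}

We set $A:=a/\sqrt\delta$ and $B:=b/\delta$, and we denote by a prime the derivative with respect to the time rescaled by $\sqrt\delta$. Let $W(A):=-A^2/\sqrt2+\nu A^4/4$ and $\lambda:=(\sqrt2/m)^{1/2}$. By Lemmas~\ref{lem:sat} and~\ref{lem:mod}, $A$ and $B$ are bounded, $|B|\le C(|A|+s/\delta)$, and
\begin{equation}
\label{eq:AB}
|A'-B|+|mB'+W'(A)|\le C\Big(|A|\frac{\|r\|_\loc}\delta+\sqrt\delta\,|A|+\frac s{\sqrt\delta}\Big).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:exit}}

If $T_0=\infty$, then $|A|<\sqrt\delta$ and $\|r\|_\loc\le C\delta^{3/2}$ for all positive times. Let $\bar A$ be the supremum of $|A|$ over these times, and $\varkappa:=\sqrt\delta\,(\bar A+s/\delta)$. By \eqref{eq:AB}, the functions $A_\pm:=B\pm\lambda A$ satisfy
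$$
A_\pm'=\pm\lambda A_\pm+O(\varkappa).
$$
Since $A_+$ is bounded, integrating from $+\infty$ gives $|A_+|\le C\varkappa$. Integrating from $0$ gives $|A_-|\le Cs/\delta+C\varkappa$. Hence $\bar A\le Cs/\delta$ and $\varkappa\le Cs/\sqrt\delta$. Since $|A(0)|\le Cs/\sqrt\delta$, we conclude that $|B(0)|\le Cs/\sqrt\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:relax}}

We work with $\tau=\sqrt\delta(t-T_0)\in[0,M/\sqrt\delta]$. Changing $(A,B)$ into $(-A,-B)$ if necessary, we may assume that $A(0)=\sqrt\delta$. By the definition of $T_0$, we then have $A'(0)\ge0$. We set
$$
e:=\frac m2B^2+W(A)=\frac\cH{\delta^2},\qquad D(\tau):=\int_0^\tau A^2B^2 .
$$
Proposition~\ref{prop:law} gives
\begin{equation}
\label{eq:eD}
\Big|e(\tau)+\frac{\sqrt\delta}{2\sqrt2}D(\tau)\Big|\le C\delta^{7/10}(1+\tau).
\end{equation}
It also gives $\|r\|_\loc\le C\sqrt M\delta^{6/5}$, so that the right-hand side of \eqref{eq:AB} is $o(1)|A|+O(\delta)$ as $\delta\to0$. Consequently, as long as $A\ge\sqrt\delta/2$, the ratio $\xi:=B/A$ is bounded, and
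\begin{equation}
\label{eq:xi}
(\log A)'=\xi+o(1),\qquad\xi'=\lambda^2-\xi^2-\frac\nu mA^2+o(1).
\end{equation}
We fix $\alpha>0$, independent of $\delta$, such that $\nu\alpha^2/m\le\lambda^2/8$.

\setcounter{step}{0}
\begin{step}
Let $\alpha'\ge\sqrt\delta/2$. An interval on which $\alpha'\le A\le\alpha$ has length at most $C(1+\log(\alpha/\alpha'))$. Moreover, $A$ reaches $\alpha$ at a time $\tau_1\le C\log(1/\delta)$, and $A\ge\sqrt\delta/2$ on $[0,\tau_1]$.
\end{step}

On such an interval, $\xi'\ge\lambda^2/2$ whenever $|\xi|\le\lambda/2$. Hence $\xi$ can only cross $[-\lambda/2,\lambda/2]$ upwards, in a time at most $2/\lambda$. Before the crossing we have $(\log A)'\le-\lambda/4$, and after it $(\log A)'\ge\lambda/4$. This proves the first assertion.

At $\tau=0$, we have $\xi\ge-o(1)$. The function $\log A$ therefore decreases by at most $o(1)$ before it starts growing linearly. This proves the second assertion.

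\begin{step}
There is $c_1>0$ such that $D(\tau+1)-D(\tau)\ge c_1$ whenever $A(\tau)\ge\alpha$ and $e(\tau)\ge e_*/2$.
\end{step}

Otherwise, we let $\delta\to0$ in \eqref{eq:AB} along a sequence of counterexamples. We obtain a solution of $m_0A''+W_0'(A)=0$ on a unit interval, with $AA'\equiv0$, $A(0)\ge\alpha$ and energy at least $e_*/2$. This is impossible, since the positive equilibrium has energy $e_*$.

\begin{step}
For any small $\kappa>0$ and for $\delta$ small enough, there is a time $\tau_\kappa\le C\kappa\log(1/\kappa)/\sqrt\delta$ such that $A>0$ on $[0,\tau_\kappa]$ and $\sqrt\delta\,D(\tau_\kappa)\ge c\kappa$.
\end{step}

Let $\tau_{j+1}$ be the first time $\tau\ge\tau_j+1$ at which $A\ge\alpha$. We show by induction on $1\le j\le\kappa/\sqrt\delta$ that $A>0$ on $[0,\tau_{j+1}]$ and
\begin{equation}
\label{eq:tauj}
\tau_{j+1}-\tau_j\le C_1\log\frac1{j\sqrt\delta}.
\end{equation}
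Assume this for the indices less than $j$. Summing and using Step~1, we get
$$
\tau_j\le C_2\,j\log\frac1{j\sqrt\delta}\le C_2\frac{\kappa\log(1/\kappa)}{\sqrt\delta},
$$
where $C_2$ depends only on $C_1$. Since $D(\tau)\le C\tau$, it follows from \eqref{eq:eD} that $e\ge e_*/2$ on $[0,\tau_j]$ when $\kappa$ is small. By Step~2, $D(\tau_j+1)\ge c_1j$.

For $\tau_j+1\le\tau\le\tau_j+\log^2(1/\delta)$, estimate \eqref{eq:eD} then gives
$$
-\frac{A^2}{\sqrt2}\le e\le-\frac{c_1j\sqrt\delta}{2\sqrt2}+O\big(j\,\delta^{7/10}\log^2(1/\delta)\big)\le-\frac{c_1j\sqrt\delta}4 .
$$
On $[\tau_j,\tau_j+1]$, the function $A$ is bounded below by \eqref{eq:xi}. Hence $A\ge c(j\sqrt\delta)^{1/2}$ up to the time $\tau_j+\log^2(1/\delta)$. Step~1 now gives \eqref{eq:tauj}, with a constant that does not depend on $C_2$. This closes the induction. We take $\tau_\kappa:=\tau_j+1$ for the largest admissible $j$.

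\begin{step}
Conclusion.
\end{step}

Since $D$ is non-decreasing, Step~3 and \eqref{eq:eD} give $e\le-c\kappa+o(1)<0$ on $[\tau_\kappa,M/\sqrt\delta]$. Thus $A$ does not vanish on $[0,M/\sqrt\delta]$.

Consider any sequence of solutions with $\delta\to0$. The functions $\theta\mapsto\sqrt\delta\,D(\theta/\sqrt\delta)$ are uniformly Lipschitz on $[0,M]$. By \eqref{eq:eD}, up to a subsequence, $e(\theta/\sqrt\delta)$ converges uniformly to a non-increasing Lipschitz function $f(\theta)\ge e_*$, with $f(0)=0$. Since $\kappa$ is arbitrary in Step~3, we have $f(\theta)<0$ for $\theta>0$.

Fix $0<\theta_1<\theta_2\le M$, and divide $[\theta_1/\sqrt\delta,\theta_2/\sqrt\delta]$ into intervals of a fixed large length. On each of them, by \eqref{eq:AB}, the pair $(A,B)$ is $o(1)$-close to an exact solution of the limit oscillator. The energies of these solutions lie in a compact subset of $[e_*,0)$, on which the periods are bounded. Letting first $\delta\to0$, and then the length tend to infinity, we obtain
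$$
f(\theta_2)-f(\theta_1)=-\frac1{2\sqrt2}\int_{\theta_1}^{\theta_2}\cG(f(\theta))\,d\theta,
$$
where $\cG(e_*):=0$.

The function $\cG$ is continuous and positive on $(e_*,0)$. By the harmonic approximation at the bottom of the well,
$$
\cG(e)\sim\frac{\sqrt2}{m_0\nu_0}(e-e_*)\qquad\text{as }e\to e_*.
$$
As $e\to0$, the period is of order $\log(1/|e|)$, and so is $1/\cG(e)$. Hence $1/\cG$ is integrable at $0$ and not at $e_*$. This justifies \eqref{def:fe} and the rate stated after it. Separating variables on $(0,M]$, where $f<0$, we find that $f=\fe$. The limit does not depend on the subsequence, which completes the proof of Lemma~\ref{lem:relax}. \qed

\end{document}
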